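\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}
\title[Quaternionic lattices and projective surfaces]{Quaternionic lattices and fundamental groups of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every large even $p$ we construct a smooth complex projective surface whose fundamental group is, up to a finite central subgroup, an arithmetic lattice in the non--hermitian group $\Sp(p,5p+5)$. The lattice is the monodromy group of a weight two variation of Hodge structure with multiplication by the Hurwitz quaternions, and its relations are found by studying the degenerations of this variation.
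\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the problem of deciding which lattices in simple Lie groups are fundamental groups of compact K\"ahler manifolds. Lattices in groups of hermitian type give the classical examples, and Simpson's theory excludes higher rank groups without a compact Cartan subgroup. The quaternionic unitary groups $\Sp(p,q)$ belong to neither class. We show that, up to a finite kernel, their lattices do occur.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $p$ be a sufficiently large even integer. There are a smooth complex projective surface $S$, a torsion--free arithmetic lattice $\Gamma'\subset\Sp(p,5p+5)$ and an exact sequence
$$
1\to F\to\pi_1(S)\to\Gamma'\to1
$$
in which $F$ is finite and central.
\end{theorem}

The surface is obtained from a family of elliptic surfaces. Write $p=2n-2$, fix a binary cubic form $\kappa$ with distinct zeros $o_1,o_2,o_3\in\C^\times\subset\PP^1$, and let $\cA$ be the space of pairs $(a,b)$ of binary forms of degrees $4n-3$ and $6n-3$. The general surface
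\begin{equation}\label{eq:family}
y^2=x^3+\kappa a\,x+\kappa b
\end{equation}
has cuspidal fibres over the $o_k$. We twist its cohomology by a local system on $\PP^1-\{o_1,o_2,o_3\}$ with binary tetrahedral monodromy. This gives a quaternionic hermitian space $V$ of signature $(p,5p+5)$ with an action of $\pi_1(\cA-\Delta)$. Here $\Delta$ is the closure of the locus where \eqref{eq:family} has a node away from the three fixed fibres.

Let $G$ be the quotient of $\pi_1(\cA-\Delta)$ by the normal subgroup generated by the squares of the meridians of $\Delta$ and by two loops $\zeta_{13},\zeta_{14}$. These loops, defined in \S\ref{ss:loops}, come from degenerations with a singular point of type $E_{13}$ or $E_{14}$.

\begin{theorem}\label{thm:kernel}
For $n$ sufficiently large, the monodromy representation on $V$ factors through $G$. Its image $\Gamma$ is an arithmetic lattice in $\Sp(p,5p+5)$, and the kernel of $G\to\Gamma$ is finite and central.
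\end{theorem}

\begin{remark}
In Theorem \ref{thm:main} one can take for $\Gamma'$ any torsion--free subgroup of finite index in $\Gamma$. These lattices are not cocompact, and we do not determine whether $F$ can be taken to be trivial.
\end{remark}

\begin{remark}
By Borel's theorem \cite{Borel}, every finite index subgroup of $\pi_1(S)$ has $b_2=0$. So these groups do not satisfy the conjecture of Carlson and Toledo on the second Betti number of infinite K\"ahler groups (see \cite{KKM}).
\end{remark}

\subsection{Relation with other works}
Carlson and Toledo \cite{CT1} proved that cocompact lattices in $\mathrm{SO}(n,1)$, $n\geq3$, are not K\"ahler groups, and conjectured the same for cocompact lattices in all non--hermitian groups. Carlson and Hern\'andez \cite{CH} treated $F_{4(-20)}$. Simpson \cite{Simpson} showed that the real Zariski closure of a rigid representation of a K\"ahler group is of Hodge type. This obstruction also applies to non--uniform lattices and to their finite extensions, but it is silent about $\Sp(p,q)$. Theorem \ref{thm:main} shows that no obstruction of this generality exists for the groups $\Sp(p,5p+5)$ with $p$ large and even.

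The passage from a compactification with small boundary to a projective surface is the one used by Toledo \cite{Toledo} for hermitian lattices. Fundamental groups of discriminant complements are usually much larger than their monodromy groups \cite{CT2}, and presentations for some of them are due to L\"onne \cite{Lonne}. Our use of translation subgroups follows Gabrielov \cite{Gabrielov}, van der Lek \cite{vdL} and Ebeling \cite{Ebeling}. Lemma \ref{lem:K3} rests on the description of the period map of $E_{14}$ found in Looijenga's work \cite{Looijenga}.

\subsection{Strategy of proof}
Section \ref{sec:vhs} constructs a projective parameter space on which the local monodromy groups are finite outside codimension three. This reduces Theorem \ref{thm:main} to Theorem \ref{thm:kernel}. In Section \ref{sec:relations} we read off generators and relations of $G$ from degenerations of \eqref{eq:family}.

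We do not compare these with a presentation of $\Gamma$. Instead, Section \ref{sec:criterion} shows that the kernel is central as soon as the Heisenberg group attached to one isotropic vector lifts suitably to $G$. Section \ref{sec:lift} constructs the lift, first over $\Z$ and then over the quaternions. Each point $o_k$ supplies a cube root of unity, and the sphere imposes the relation that makes these three scalars generate the Hurwitz order.

Throughout, $n$ is large and $[g,h]=ghg^{-1}h^{-1}$. We say that $g$ and $h$ \emph{braid} if $ghg=hgh$.

\section{A weight two variation with quaternion multiplication}\label{sec:vhs}

\subsection{Definitions}
Let $R=\Z[i,j,\tfrac12(1+i+j+k)]$ be the Hurwitz order. The units
$$
u_1=\tfrac12(1+i+j+k),\qquad u_2=\tfrac12(1+i-j-k),\qquad u_3=(u_1u_2)^{-1}
$$
have order six and generate $R$ as a ring. Let $\LL$ be the local system of right $R$--modules of rank one on $\PP^1-\{o_1,o_2,o_3\}$ on which the standard loops act by left multiplication by the $u_k$.

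Put $m=6n-3$. For general $(a,b)\in\cA$ let $\VV$ be the local system of rational first cohomology groups of the smooth fibres of \eqref{eq:family}, and let $\iota$ be the inclusion of its base in $\PP^1$. Define
$$
V=H^1(\PP^1,\iota_*(\VV\otimes\LL)).
$$
This is a right $R_\Q$--module. The cup product gives a non--degenerate hermitian form $(\cdot,\cdot)$ on it, linear in the second variable.

The general surface has $12n-6$ nodal fibres. The local system $\VV\otimes\LL$ has rank two over $R_\Q$, and its local invariants have rank one at each nodal fibre. The same holds at $o_k$, where both factors have eigenvalues $e^{\pm\pi i/3}$.

Suppose that we cut $\PP^1$ along circles on which $\VV\otimes\LL$ has no invariants. Then $V$ is the orthogonal sum of the groups $H^1$ of the pieces. A disk containing $N$ nodal fibres and $N'$ of the points $o_k$ contributes a summand of rank
\begin{equation}\label{eq:rank}
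N+N'-2.
\end{equation}

\begin{lemma}\label{lem:V}
The space $V$ has rank $2m-1$ and signature $(2n-2,10n-5)$, and it extends to a local system on $\cA-\Delta$.
\end{lemma}
\begin{proof}
There are no global invariants, so the rank is $(12n-6)+3-4=2m-1$.

Let $\LL_\C$ be the unitary local system of complex rank two attached to $\LL$. The $(2,0)$--part of $H^1(\PP^1,\iota_*(\VV\otimes\LL_\C))$ consists of the square integrable holomorphic $2$--forms with values in $\LL_\C$ \cite{Zucker}. If $s$ is a coordinate at $o_k$, then $s^\lambda\,dx\,ds/y$ is square integrable near the cuspidal fibre exactly when $\lambda>-5/6$. The smallest allowed exponents are therefore $1/6$ and $-1/6$. They define an extension $\mathcal E$ of $\LL_\C\otimes\mathcal O$ of degree zero, independent of $n$. Hence
$$
h^{2,0}=h^{0,2}=h^0(\mathcal E(n-2))=2n-2,
$$
which gives the signature.

Outside $\Delta$, singular fibres collide along two kinds of divisors. Either two nodal fibres merge into a cuspidal one, or $b(o_k)=0$ and a nodal fibre merges with the fibre over $o_k$ into one of type III. In both cases a small disk around the collision has no invariants on its boundary and contributes zero by \eqref{eq:rank}. So $V$ extends across these divisors.
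\end{proof}

By the Picard--Lefschetz formula, a meridian of $\Delta$ acts as a reflection
$$
\rho_\delta(x)=x+\delta(\delta,x),\qquad(\delta,\delta)=-2.
$$
The \emph{root} $\delta$ is a vanishing sphere with a generator of $\LL$ as coefficient. Such spheres avoid the three fixed fibres, so the product of two roots lies in $R$.

Let $\C^\times$ act on $\cA$ with weight $2$ on $a$ and weight $3$ on $b$. An orbit of the unit circle defines a central element $\zeta_0\in\pi_1(\cA-\Delta)$. It changes the sign of $y$, and so acts on $V$ by $-1$.

\subsection{Two degenerations}\label{ss:loops}
Choose a point of $\PP^1$ other than the $o_k$ and an affine coordinate $s$ vanishing there. Write $a=\sum a_js^j$ and $b=\sum b_js^j$. Consider the one--parameter groups
\begin{align*}
\lambda_{13}(u)&:\quad a_j\mapsto u^{10-2j}a_j\ \ (j\leq4),\qquad b_j\mapsto u^{15-2j}b_j\ \ (j\leq7),\\
\lambda_{14}(u)&:\quad a_j\mapsto u^{16-3j}a_j\ \ (j\leq5),\qquad b_j\mapsto u^{24-3j}b_j\ \ (j\leq7),
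\end{align*}
which fix the other coefficients. Apply them to a general point of $\cA$ and let $u$ run over a small circle. Let $\zeta_{13}$ be the square of the first loop and $\zeta_{14}$ the second loop. Their conjugacy classes do not depend on the choices.

As $u\to0$ the surface acquires a singularity $y^2=x^3+xs^5$ or $y^2=x^3+s^8$. The part that collapses is recovered by the respective substitutions
\begin{equation}\label{eq:rescale}
(s,x,y)\mapsto(u^2s,u^5x,u^{15/2}y),\qquad(s,x,y)\mapsto(u^3s,u^8x,u^{12}y).
\end{equation}
Cutting along a small circle around $s=0$ shows that $\zeta_{13}$ and $\zeta_{14}$ act trivially on both summands of $V$. Thus $G$ acts on $V$.

\subsection{Reduction to Theorem \ref{thm:kernel}}
Let $\mathcal P$ be the projective toric variety obtained from $(\cA-0)/\C^\times$ by two weighted blow--ups, one given by $\lambda_{13}$ at $0\in\PP^1$ and the other by $\lambda_{14}$ at $\infty$. They involve disjoint sets of coefficients. Near an exceptional divisor we use $u$ and the coefficients to which $\lambda_{13}(u)$ or $\lambda_{14}(u)$ is applied as homogeneous coordinates.

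Let $\mathcal P^\circ\subset\mathcal P$ be the image of the subset $a\neq0$, $b\neq0$ of $\cA-\Delta$. Then $\pi_1(\mathcal P^\circ)=\pi_1(\cA-\Delta)/\langle\zeta_0\rangle$ maps onto $\Gamma/\{\pm1\}$.

\begin{lemma}\label{lem:finite}
The local monodromy groups are finite at all points of $\mathcal P$ outside a closed subset of codimension at least three.
\end{lemma}
\begin{proof}
The monodromy preserves a lattice, so it is finite on any definite summand of $V$.

First consider points off the exceptional divisors. Outside codimension three the Weierstrass equation is minimal and the fibres over the $o_k$ have type II, III or IV. Cut off a small disk around each $o_k$ of type III or IV. By \eqref{eq:rank} it contributes a summand of rank at most one. Over the rest of $\PP^1$ the surface has only rational double points, and the local monodromy acts through their Weyl groups.

Outside codimension two in the first exceptional divisor we have $a_5\neq0$ or $b_7b_8\neq0$. On the second, similarly, either $b_8\neq0$, or $a_5\neq0$ and $(a_6,b_9)$ is general. Cut along the circles $|s|=\epsilon$ and $|s|=|u|^w/\epsilon$, where $w=2$ or $3$ respectively.

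The surfaces over the two nested disks are Milnor fibres of singularities from the list
$$
x^3+s^7,\quad x^3+xs^5,\quad x^3+s^8,\quad x^3+a'xs^6+b's^9,
$$
that is, $E_{12},E_{13},E_{14},J_{3,0}$. In all four cases $\VV$ has no invariants on the boundary, and the Milnor lattice is non--degenerate of positive index two. Hence the annulus contributes a definite summand.

Over the inner disk the family extends to $u=0$ after the substitution \eqref{eq:rescale}, up to the sign of $y$. Outside codimension two in the divisor, the limit has only rational double points. So the monodromy on this summand is finite too. The outer region is treated as before, and the arguments at $0$ and $\infty$ are independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:kernel}]
Let $\Gamma'\subset\Gamma$ be torsion--free of finite index, and regard it as a subgroup of $\Gamma/\{\pm1\}$. Its preimage $G'$ in $G/\langle\zeta_0\rangle$ is a finite central extension of $\Gamma'$. Let $Y$ be the normalization of $\mathcal P$ in the corresponding finite cover of $\mathcal P^\circ$.

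Over the points described in Lemma \ref{lem:finite}, the local monodromy groups on $Y$ are finite subgroups of $\Gamma'$ and hence trivial. The conjugates of the squared meridians of $\Delta$, of $\zeta_{13}$ and of $\zeta_{14}$ lift to powers of meridians of divisors in $Y$. Therefore we have surjections
$$
G'\to\pi_1(Y_{\mathrm{reg}})\to\Gamma'.
$$

Let $S_0$ be a general two--dimensional linear section of $Y$. It avoids the preimage of the subset excluded in Lemma \ref{lem:finite}. The Lefschetz theorem for smooth quasi--projective varieties \cite[Part II, \S1.2]{GM} gives $\pi_1(S_0\cap Y_{\mathrm{reg}})=\pi_1(Y_{\mathrm{reg}})$. This group maps onto $\pi_1(S)$, where $S$ is a resolution of $S_0$. The map to $\Gamma'$ factors through $\pi_1(S)$ because the local monodromy groups along $S_0$ are trivial.
\end{proof}

\section{Generators and relations}\label{sec:relations}

We take as base point a pair $(0,b)$, where $b$ has distinct zeros $p_1,\dots,p_m$ different from the $o_k$. Let $\mathcal B\subset\cA-\Delta$ be the set of all such pairs. Its fundamental group acts through the braid group on isotopy classes of arcs.

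\subsection{Edges and legs}\label{ss:arcs}
We consider embedded arcs whose interiors avoid the points $p_j$ and $o_k$. An \emph{edge} is such an arc joining two of the $p_j$. A \emph{leg} joins some $p_j$ to some $o_k$.

\subsubsection{}
Contracting an edge $\alpha$ produces a singularity of type $A_2$, which $\cA$ unfolds versally. The local fundamental group has image $\mathfrak S_3$ in $G$. We write $\Phi(\alpha)$ for its set of three involutions and $A_2(\alpha)$ for the span of the vanishing cycles. The half twist $c_\alpha$ is the loop in the constant term of the unfolding, so it is a product of two distinct elements of $\Phi(\alpha)$.

\subsubsection{}
Now contract a leg. In a coordinate $s$ at $o_k$ write $\kappa a=sA$ and $\kappa b=sB$, where $A$ is small and $B$ has a simple zero $s_0$ near $0$. The critical value of $27B^2+4sA^3$ near $0$ has the form
$$
A(s_0)^3\,\bigl(4s_0+A(s_0)h\bigr)
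$$
with $h$ holomorphic in the parameters. The first factor accounts for cuspidal fibres, and the second is a local equation of $\Delta$. So $\Delta$ is smooth here. The local group in $G$ is generated by one involution, namely the loop in $\mathcal B$ that moves $s_0$ once around $o_k$.

\subsubsection{}\label{sss:D4}
These local groups are equivariant under $\pi_1(\mathcal B)$. The groups of disjoint arcs commute, because the arcs can be contracted simultaneously and $\cA$ unfolds the two degenerations independently.

Suppose that edges $\alpha,\beta$ meet only in one endpoint. Contracting both gives a versally unfolded $D_4$ singularity. By \cite{Brieskorn}, $\Phi(\alpha)$ and $\Phi(\beta)$ generate a copy of the Weyl group of $D_4=A_2(\alpha)\oplus A_2(\beta)$, where the sum is not orthogonal.

Put $\gamma=c_\alpha(\beta)$ and $\gamma'=c_\alpha^{-1}(\beta)$. Since $c_\beta^3=1$, conjugation by $c_\beta$ permutes $\Phi(\alpha),\Phi(\gamma),\Phi(\gamma')$ cyclically. Hence the roots of any two of the four edges span $D_4$, and the four sets $\Phi$ partition its twelve reflections. These reflections also fall into three \emph{frames} of four commuting ones. Each edge contributes one element to each frame, and $c_\beta$ permutes the frames cyclically.

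\begin{lemma}\label{lem:braid}
If a leg and an edge $\alpha$ meet only in one endpoint, then the involution $r$ of the leg braids with every element of $\Phi(\alpha)$.
\end{lemma}
\begin{proof}
After contracting both arcs and rescaling we may use the model
$$
y^2=x^3+Asx+s(s^2-2s+\lambda),\qquad A,\lambda\in\C,
$$
with base point $(A,\lambda)=(0,1/2)$. It is singular at a point with $s\neq0$ when $-\lambda$ is a critical value of $x^3/s+Ax+s^2-2s$. This happens for
$$
\lambda=3s^2-2s,\qquad s(s-1)^2=\eta,\qquad\text{where }\eta=-A^3/108.
$$
For $0<\eta<4/27$ the solutions satisfy $0<s_0<1/3<s_1<1<s_2<4/3$. The corresponding values satisfy $\lambda_1<1<\lambda_2$ and
$$
\lambda_1-\lambda_0=(s_1-s_0)(4-3s_2)>0.
$$
For small $\eta$ the meridian of $\lambda_0$ is $r$ and that of $\lambda_1$ lies in $\Phi(\alpha)$. At $\eta=4/27$ the two critical points merge into an $A_2$ singularity, so these meridians braid.

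Finally, the symmetry $a\mapsto e^{2\pi i/3}a$ preserves $\Delta$ and fixes $\mathcal B$ pointwise. It fixes $r$ and permutes $\Phi(\alpha)$ cyclically.
\end{proof}

\subsection{Generators}
Choose a disk $D$ containing the $p_j$ but no $o_k$, and a chain of edges in $D$ joining $p_1,\dots,p_m$ in order. Trivialize $\LL$ over $D$ and put $\mu=2m-2$.

We choose a basis of roots $\delta_{2j-1},\delta_{2j}$ for the $j$-th edge. By \S\ref{sss:D4} we can do this inductively so that $\delta_{2j+1}\perp\delta_{2j-1}-\delta_{2j}$ and $\delta_{2j+2}\perp\delta_{2j-1}$. With suitable signs,
$$
(\delta_j,\delta_l)=-1\ \text{ if }|j-l|\in\{1,2\},\qquad(\delta_j,\delta_l)=0\ \text{ if }|j-l|\geq3.
$$
Let $t_j\in G$ be the involution of $\delta_j$. Then $t_j$ and $t_l$ braid in the first case and commute in the second. Among three consecutive roots, the involution of each commutes with that of the difference of the other two. We set
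$$
L_j=\Z\delta_1+\dots+\Z\delta_j,\quad W_j=\langle t_1,\dots,t_j\rangle,\quad L=L_\mu,\quad W=W_\mu.
$$
The lattice $L$ is the Milnor lattice of $y^2=x^3+s^m$. It is non--degenerate of rank $\mu$, because $6\nmid m$.

From now on $\alpha$ is the last edge of the chain, $\beta$ is the preceding one, and $c=c_\alpha$. Let $\alpha_1,\alpha_2,\alpha_3$ be roots of $\alpha$ with sum zero, and let $w_1,w_2,w_3$ be their involutions. We number them so that $c=w_1w_2$. Then $c\alpha_1=\alpha_2$ and $c\alpha_2=\alpha_3$.

Choose legs from $p_m$ to the three points $o_k$, otherwise disjoint from one another and from the chain, with involutions $r_k$. They commute with $W_{\mu-2}$. Numbered in the appropriate order, they satisfy the standard relations of the braid group of a punctured disk:
\begin{equation}\label{eq:braidrel}
d_k:=(r_kc)^2=(cr_k)^2,\qquad[r_k,c^{-1}r_lc]=1\quad(k<l).
\end{equation}
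Put $r_0=r_1r_2r_3$. This element moves $p_m$ once around all three points $o_k$. From \eqref{eq:braidrel} one obtains
\begin{equation}\label{eq:ddd}
d_1d_2d_3=(r_0c)^2c^4.
\end{equation}

By Lemma \ref{lem:braid}, $w_lr_k$ conjugates $w_l$ to $r_k$. Since $d_k=(w_1r_k)^{-1}(w_2r_k)c$, the element $d_k$ commutes with $w_1$. It also commutes with $c$, and hence with $\Phi(\alpha)$. The braid $d_k$ carries $\alpha$ once around $o_k$, so it multiplies $\alpha_1$, up to sign, by the monodromy of $\LL$ along that loop. These three scalars generate $R$.

The root $\vartheta_k$ of $r_k$ is orthogonal to $L_{\mu-2}$, so it is not proportional to any $\alpha_l$. By Lemma \ref{lem:braid}, $(\vartheta_k,\alpha_l)$ is then a unit. We normalize $(\vartheta_k,\alpha_1)=1$.

\begin{lemma}\label{lem:gen}
The group $G$ is generated by $t_1,\dots,t_\mu,r_1,r_2,r_3$, and their roots span $V$.
\end{lemma}
\begin{proof}
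The equation of $\Delta$ is weighted homogeneous and does not vanish at a general point $(0,b')$. It is therefore monic along lines with direction $(0,b')$. By the theorem of Zariski and van Kampen, $G$ is generated by the meridians in a general such line.

Take this line close to a general line in $\{a=0\}$. Its meridians then lie in local groups of edges and legs. Every edge or leg is obtained from a chosen one by a braid, and the braid group is generated by the chosen half twists and the loops $r_k$. This proves the first assertion.

A vector orthogonal to all the roots is fixed by $G$, and $\zeta_0$ acts by $-1$. So it is zero.
\end{proof}

\subsection{The lattice}
Let $\tilde\Lambda$ be the free $R$--module on the $\delta_j$ and $\vartheta_k$, with the hermitian form induced from $V$. Let $\Lambda\subset V$ be its image, a $G$--stable lattice. Each reflection in a basis vector also acts on $\tilde\Lambda$. We write $\tilde r_0$ for the product $\rho_{\vartheta_1}\rho_{\vartheta_2}\rho_{\vartheta_3}$ acting on $\tilde\Lambda$.

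\begin{lemma}\label{lem:sphere}
The element $r_0$ preserves $L$, and $r_0^{-1}w_lr_0\in W$. Put $\alpha_l'=r_0^{-1}\alpha_l\in L$. Then the kernel of $\tilde\Lambda\to\Lambda$ is generated by
$$
\nu_l=\alpha'_l-\tilde r_0^{-1}\alpha_l,\qquad l=1,2.
$$
\end{lemma}
\begin{proof}
On the sphere, $r_0^{-1}(\alpha)$ is isotopic to an edge $\alpha'\subset D$ such that $\alpha\cup\alpha'$ encloses $p_1,\dots,p_{m-2}$. So $r_0^{-1}w_lr_0\in\Phi(\alpha')\subset W$, and $r_0^{-1}\alpha_l$ is a root of $A_2(\alpha')\subset L$ times a unit. Pairing with the roots of $\beta$, which $r_0$ fixes, shows that the unit is $\pm1$. Thus $r_0^{-1}$ maps $L$ isometrically into itself, and hence onto itself.

Let $L'$ be the span of $\delta_3,\dots,\delta_\mu$. Slide $\alpha'$ across $p_1$ to obtain an edge $\alpha''$ with $A_2(\alpha'')\subset L'$. By \S\ref{sss:D4}, $A_2(\alpha')\oplus A_2(\alpha'')$ is the lattice $D_4$ of a disk containing $p_1,p_{m-1},p_m$. This disk contains an edge obtained from the first edge of the chain by braiding $p_2,\dots,p_m$, and such braids act trivially on $L/L'$. Hence $\alpha'_1,\alpha_2'$ project to a basis of $L/L'$.

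It follows that $\tilde\Lambda/(\nu_1R+\nu_2R)$ is free on $\delta_3,\dots,\delta_\mu,\vartheta_1,\vartheta_2,\vartheta_3$. Its rank $2m-1$ is the rank of $\Lambda$, so it equals $\Lambda$.
\end{proof}

\subsection{Relations coming from K3 surfaces}
The next lemma is the only place where we use the relations $\zeta_{13}=\zeta_{14}=1$.

\begin{lemma}\label{lem:K3}
The group $W_{14}$ acts faithfully on $L_{14}$.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the space of smooth affine surfaces
$$
y^2=x^3+\sum_{j\leq5}A_js^j\,x+s^8+\sum_{j\leq7}B_js^j,
$$
taken up to translation of $s$. Contracting the first seven edges gives a homomorphism $\pi_1(\mathcal S)\to G$. Its image is $W_{14}$, by the argument of Lemma \ref{lem:gen}. We must show that it kills the kernel of the monodromy on $L_{14}$.

Each member completes to an elliptic K3 surface with the $2$--form $dx\,ds/y$ and a fibre of type $\mathrm{IV}^*$ at infinity. The components of that fibre are labelled by the sign of $y/s^4$. Together with the section they span $U\oplus E_6$, whose orthogonal complement is $L_{14}$. Isomorphisms preserving the fibration, the section, this fibre and the form are given by
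$$
(s,x,y)\mapsto(\lambda s+\lambda',\lambda^2x,\lambda^3y).
$$
Those that also preserve the normal form and the labelling have $\lambda=1$.

Let $\Omega$ be a component of $\{\omega\in L_{14}\otimes\C:(\omega,\omega)=0,\ (\omega,\bar\omega)>0\}$. The global Torelli theorem and the surjectivity of the period map \cite[Ch.~6--7]{Huybrechts} identify the marked members of $\mathcal S$ having period in $\Omega$ with the complement of a locally finite union of hyperplanes. These are of two kinds: either the affine surface becomes singular, or the fibre at infinity becomes of type $\mathrm{III}^*$ or $\mathrm{II}^*$.

The kernel of the monodromy is the fundamental group of this complement. It is normally generated by the loop $e^{i\theta}\omega$, which generates $\pi_1(\Omega)$, and by the meridians of the hyperplanes. The form has weight $8+3-12=-1$ under $\lambda_{14}$, so the first loop maps to a conjugate of $\zeta_{14}^{\pm1}$. Meridians of the first kind map to squares of meridians of $\Delta$.

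Near a general point of a hyperplane of the second kind we have instead the normal form $A_5=1$, $A_4=0$, with $s^8$ replaced by $v^2s^8$. The sign of $v$ records the labelling. This normal form is unique. Also, the point has trivial stabilizer in the group of changes of marking: the only candidate is the reflection in the generator of $E_6^\perp\subset E_7$, which acts non--trivially on the discriminant group of $L_{14}$. By the Torelli theorem, $A_0,\dots,A_3,B_0,\dots,B_7,v$ are therefore local coordinates on $\Omega$, and the hyperplane is $v=0$.

In the monic normal form its meridian is the loop $(v^{4-j}A_j,\,v^{6-j}B_j)$. Applying $\lambda_{14}(v)$ turns this into $(v^{20-4j}A_j,\,v^{30-4j}B_j)$, which is the loop $\lambda_{13}(v^2)$. So the meridian maps to a product of conjugates of $\zeta_{13}$ and $\zeta_{14}^{-1}$.
\end{proof}

\section{Quadratic modules and a criterion for centrality}\label{sec:criterion}

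\subsection{Eichler transformations}\label{ss:eichler}
Let $\mathcal O$ be $\Z$ or $R$, and put $I=\{u-\bar u:u\in\mathcal O\}$. A \emph{quadratic module} is a right $\mathcal O$--module $M$ with a hermitian form and a map $q:M\to\mathcal O/I$ such that
$$
q(xu)=\bar uq(x)u,\quad q(x+y)=q(x)+q(y)+(x,y),\quad(x,x)=q(x)+\overline{q(x)}.
$$
Reflections in vectors with $q=-1$ preserve $q$.

The even lattice $L$ is a quadratic module over $\Z$. On $\tilde\Lambda$ there is a unique $q$ equal to $-1$ on the basis. The vectors $\nu_l$ lie in the radical and are differences of vectors with $q=-1$, so $q(\nu_l)=0$. By Lemma \ref{lem:sphere}, $q$ descends to a $G$--invariant quadratic form on $\Lambda$.

A vector $v$ is \emph{unimodular} if $(v,M)=\mathcal O$. A \emph{hyperbolic pair} $(e,f)$ satisfies $q(e)=q(f)=0$ and $(e,f)=1$. The \emph{Witt index} is the largest number of mutually orthogonal hyperbolic pairs. For $x\in e^\perp$ and $u\in\mathcal O$ representing $q(x)$, put
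$$
E(e,x,u)(z)=z+x(e,z)-e(x,z)-eu(e,z).
$$
We omit $u$ when it plays no role. These isometries form a group $\cU(e)$, a central extension of $e^\perp/e\mathcal O$ by $I$ with commutator pairing $\pm((x,y)-(y,x))$. It acts simply transitively on the $f'$ for which $(e,f')$ is hyperbolic.

If $q(\delta)=-1$ and $\delta\perp e$, then
\begin{equation}\label{eq:spread}
\rho_{\delta+e}\rho_\delta=E(e,\delta,-1),\qquad[\rho_\delta,E(e,x)]=E(e,\delta(\delta,x)).
\end{equation}

Both rings are Euclidean. Given orthogonal hyperbolic pairs $(e_j,f_j)$, elementary matrices act on the $e_j$ and dually on the $f_j$. With them we can make $N$ given vectors orthogonal to all but $N$ of the $e_j$, and then to all but $2N$ of the pairs. In particular, $N$ vectors are orthogonal to some hyperbolic pair if the Witt index exceeds $2N$.

\begin{lemma}\label{lem:transitive}
Let $(e,f)$ be a hyperbolic pair and $\mathcal G=\langle\cU(e),\cU(f)\rangle$.
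\begin{enumerate}
\item[(i)] If $v\perp e,f$ is unimodular and $u$ represents $q(v)$, then $f+eu\in\mathcal Gv$.
\item[(ii)] If $\{e,f\}^\perp$ has Witt index at least two, then $\mathcal G$ is transitive on the unimodular vectors with any given value of $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), use $\cU(f)$ to arrange $(e,v)=1$, and then use $\cU(e)$. For (ii), choose two further pairs $(e_j,f_j)$. By (i), $\mathcal G$ contains the groups $\cU(e_j)$ and $\cU(f_j)$, and hence the elementary matrices for the three pairs. These move any vector into $\{e,f\}^\perp$.
\end{proof}

\subsection{The criterion}
We use the following theorem of Friedrich \cite[\S3]{Friedrich}, which extends \cite{MvdK}. Over a ring of finite unitary stable rank, the poset of non--empty sequences of mutually orthogonal hyperbolic pairs in a quadratic module is connected and simply connected once the Witt index exceeds a constant depending only on the ring. Rings that are finite $\Z$--modules have finite unitary stable rank \cite{MKV,MvdK}.

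\begin{proposition}\label{prop:criterion}
Let a group $\mathsf G$ act on a quadratic module $M$ of sufficiently large Witt index, and let $(e,f)$ be a hyperbolic pair. Suppose that $\mathsf G$ is generated by a subgroup $P$ fixing $e$ and an involution $\sigma$ exchanging $e$ and $f$. Assume:
\begin{enumerate}
\item[(i)] $P=TH$, where $T$ is normal in $P$ and maps isomorphically onto $\cU(e)$, and $H$ centralizes $\sigma$;
\item[(ii)] $H$ is transitive on the unimodular $v\in\{e,f\}^\perp$ with $q(v)=-1$;
\item[(iii)] for one such $v$, the element $\tau\in T$ with $\tau f=e+f+v$ satisfies $\sigma\tau\sigma\in P\sigma P$.
\end{enumerate}
Then $P$ is the stabilizer of $e$, and the kernel of the action commutes with every conjugate of $\sigma$.
\end{proposition}
\begin{proof}
Let $X$ be the graph whose vertices are the unimodular vectors with $q=0$ and whose edges are the hyperbolic pairs. Let $\tilde X$ be the graph on $\mathsf G/P$ in which $gP$ and $g'P$ are adjacent if $g^{-1}g'\in P\sigma P$. It is connected. By (i) we have $P\sigma P=T\sigma P$, so the map $\tilde X\to X$, $gP\mapsto ge$, is bijective on the neighbours of each vertex. It is therefore a covering.

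The third vertex of a triangle on the edge $(e,f)$ has the form $e+f+v$, with $v\perp e,f$ and $q(v)=-1$. Call the triangle \emph{good} if $v$ is unimodular, and use the same term for any other edge. By (ii) and (iii), all lifts of good triangles are closed.

Suppose that $v_1,\dots,v_N$, with $N\leq6$, are vertices and that $(v_j,x)=1$ for some $x$ and all $j$. Choose a hyperbolic pair $(e^*,f^*)$ orthogonal to $x$ and the $v_j$, and a representative $u$ of $q(x)$. Then
\begin{equation}\label{eq:cone}
g=x+f^*-e^*u
\end{equation}
is a vertex adjacent to all $v_j$. It forms a good triangle with every edge among them, since $(e^*,g)=1$. So every closed path on $v_1,\dots,v_N$ has closed lifts.

Let $h=(e_1,f_1)$ and $h'=(e_2,f_2)$ be orthogonal hyperbolic pairs. Taking $x=e_1+f_1+e_2+f_2$ gives a vertex $g$ adjacent to all four vectors. The path $e_1,g,e_2$ identifies the fibres over $e_1$ and $e_2$. This does not depend on $g$, because $f_1+f_2-e_1$ has product $1$ with $e_1$, $e_2$ and every such $g$. For three mutually orthogonal pairs we can use a single $g$, so the identifications are compatible. By Friedrich's theorem there is a compatible choice of points $\xi(h)\in\tilde X$ over the first vector of each hyperbolic pair $h$.

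The points $\xi(e_1,f_1)$ and $\xi(f_1,e_1)$ are adjacent, as we see by comparing both with some $\xi(h')$ through \eqref{eq:cone}. Moreover $\xi(e_1,f_1)=\xi(e_1,f_1')$ for any two partners of $e_1$. Indeed, choose $h'$ orthogonal to both pairs. Construct the connecting vertices $g,g'$ by \eqref{eq:cone}, using auxiliary pairs $(e^*,f^*)$ and $(e^{**},f^{**})$ orthogonal to each other and to all the other vectors involved. For suitable $u,u'$ the vector $f_1+f_2+e^*u+e^{**}u'$ has product $1$ with $e_1,g,e_2,g'$, so the two paths give the same identification.

Thus $\xi$ is a section of the covering. As $\tilde X$ is connected, $\tilde X=X$ and $P$ is the stabilizer of $e$. The kernel lies in $P=TH$ and fixes $f$, so it lies in $H$ and commutes with $\sigma$. Being normal, it commutes with all conjugates of $\sigma$.
\end{proof}

\section{Lifting the Heisenberg group}\label{sec:lift}

We apply Proposition \ref{prop:criterion} first to $W$ acting on $L$ and then to $G$ acting on $\Lambda$. Put
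$$
e=\delta_1-\delta_2-\delta_3+2\delta_4-2\delta_6+\delta_7+\delta_8-\delta_9,
$$
and let $e[l]$ be the vector obtained by adding $l$ to all indices. A direct calculation gives
$$
(e[l],\delta_{l+11})=1,\qquad(e[l],\delta_{l-1})=-1,\qquad(e[l],\delta_j)=0\ \text{ otherwise}.
$$
The pairs $(e[l],e[l]+\delta_{l+11})$ with $13\mid l$ are hyperbolic and mutually orthogonal, so the Witt indices of $L$ and $\Lambda$ tend to infinity with $n$. We set
$$
\sigma=t_{11},\quad f=\sigma e,\quad P_0=\langle t_j:j\neq11\rangle,\quad P=\langle P_0,r_1,r_2,r_3\rangle.
$$
The lattice $Q=L\cap e^\perp$ has basis $\delta_j$, $j\neq11$.

\subsection{Adding one root}
In the next lemma, $t_x$ denotes a given involution in $G$ acting as $\rho_x$.

\begin{lemma}\label{lem:extend}
Let $Q_1\oplus\Z\delta$ be a subgroup of $\Lambda$ with integral products, where $\delta$ is a root. Let $P_1$ be generated by involutions $t_x$ for certain roots $x\in Q_1$, and let $\tau:Q_1\to G$ be a $P_1$--equivariant homomorphism. Assume that $t_\delta$ commutes with $\tau(Q_1\cap\delta^\perp)$. Assume also that each $x$ satisfies one of the following, the second at least once:
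\begin{enumerate}
\item[(a)] $(x,\delta)=0$ and $t_x$ commutes with $t_\delta$;
\item[(b)] $(x,\delta)=\pm1$, $t_x$ braids with $t_\delta$, and $(v,x)=1$ for some $v\in Q_1\cap\delta^\perp$.
\end{enumerate}
Then $\tau$ extends to a $\langle P_1,t_\delta\rangle$--equivariant homomorphism on $Q_1\oplus\Z\delta$.
\end{lemma}
\begin{proof}
Take $x,v$ as in (b), with signs chosen so that $(x,\delta)=1$. Put
$$
y=t_\delta\tau(v+x)t_\delta=t_\delta t_x\tau(v)t_xt_\delta.
$$
This element commutes with $\tau(Q_1\cap\delta^\perp)$. It commutes with $t_x$ by the braid relation. Hence it commutes with $t_x\tau(v)t_x=\tau(v+x)$, and so with all of $\tau(Q_1)$.

Define $\tau(v+x+\delta)=y$. The extension is $t_\delta$--equivariant. For any $x',v'$ as in (b), normalized in the same way, the same calculation shows that $t_{x'}$ commutes with $\tau(v'+x'+\delta)$. Since $v'+x'+\delta\perp x'$, this gives equivariance under $t_{x'}$. In case (a), equivariance follows from $Q_1\oplus\Z\delta=Q_1+\rho_\delta Q_1$.
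\end{proof}

To check the first hypothesis we shall use a simple observation. The set
\begin{equation}\label{eq:C}
C(\delta)=\{v\in Q_1\cap\delta^\perp:[t_\delta,\tau(v)]=1\}
\end{equation}
is a subgroup. It is stable under every element that commutes with $t_\delta$, preserves $Q_1$ and under which $\tau$ is equivariant.

\subsection{The lift over $\Z$}

\begin{proposition}\label{prop:real}
There is a $P_0$--equivariant homomorphism $\tau_0:Q\to P_0$ such that $\tau_0(e)=1$ and $\tau_0(x)$ acts as $E(e,x)$. It satisfies $\tau_0(Q\cap L_j)\subset W_j$ for $j\geq12$. Moreover, $P_0$ is the stabilizer of $e$ in $W$, and the kernel of $W\to\mathrm O(L)$ is central in $W$.
\end{proposition}
\begin{proof}
The lattice $L_8$ is $E_8$, and $\theta=\delta_9+e$ is one of its roots. So $W_8$ contains an involution $t_\theta$, and $t_\theta t_9$ acts as $E(e,\delta_9)$. By \eqref{eq:spread}, every $E(e,x)$ with $x\in Q\cap L_j$, $j\geq12$, is induced by an element of $P_0\cap W_j$. Lemma \ref{lem:K3} now defines $\tau_0$ on $Q\cap L_{14}$, equivariantly for the whole stabilizer of $e$ in $W_{14}$.

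We add $\delta_j$ for $j=15,\dots,\mu$ using Lemma \ref{lem:extend}. Put $v=\delta_{j-2}-\delta_{j-1}$. Then $\pm v$ serves in (b), and $Q\cap L_{j-1}\cap\delta_j^\perp$ is spanned by $v$ and $Q\cap L_{j-3}$. The latter lies in $C(\delta_j)$, so we only need $v\in C(\delta_j)$. For $j\geq16$ this follows by applying the involution of $v$ to $\delta_{j-4}$.

Let $j=15$. Then $v+e\perp L_{12}$. By Lemma \ref{lem:transitive}(i) for $L_{12}$, there is $g\in W_{12}$ with $ge=e[1]$. The involution $gt_vg^{-1}\in W_{14}$ commutes with $t_{15}$ and has root $v+e-e[1]$. This root is orthogonal to $e$ and has product $-1$ with $\delta_{12}$. Since $e,e[1],\delta_{12}\in C(\delta_{15})$, we get $v\in C(\delta_{15})$. This completes the construction of $\tau_0$.

We now verify the hypotheses of Proposition \ref{prop:criterion}, with $T=\tau_0(Q)$ and $H_0$ the centralizer of $\sigma$ in $P_0$. The group $H_0$ contains the involutions of
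\begin{equation}\label{eq:basisM}
\delta_j\ \ (j\leq8\text{ or }j\geq14),\qquad\delta_9-\delta_{10},\qquad\delta_{10}-\delta_{12},\qquad\delta_{12}-\delta_{13}.
\end{equation}
Since $t_9=t_\theta\tau_0(\delta_9)$, the group $\tau_0(Q)H_0$ contains $t_9$, and then $t_{10},t_{12},t_{13}$. This proves (i).

The roots \eqref{eq:basisM} span $\{e,f\}^\perp\subset L$. Put $e'=e[26]$. Replace $\delta_{25}$ and $\delta_{37}$ in this list by the single root
$$
\delta_{25}-\delta_{27}+\delta_{29}-\delta_{31}+\delta_{33}-\delta_{35}+\delta_{37},
$$
whose reflection also comes from $H_0$. The new list spans $\{e,f,e'\}^\perp$, and it is connected when roots with product $\pm1$ are joined. As above, $H_0$ induces $E(e',\delta_{35})$, and so by \eqref{eq:spread} the whole group $\cU(e')$ of $\{e,f\}^\perp$. Conjugating by $t_{37}$ and using Lemma \ref{lem:transitive}(ii) gives (ii).

Finally, $\tau_0(\delta_1)=t't_1$, where $t'\in P_0\cap W_{14}$ acts as $\rho_{\delta_1+e}$. By Lemma \ref{lem:K3}, $t'$ braids with $\sigma$. Hence $\sigma\tau_0(\delta_1)\sigma=t'\sigma t't_1$, which proves (iii). All the $t_j$ are conjugate to $\sigma$ in $W$, so the kernel is central.
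\end{proof}

\subsection{Multiplication by quaternions}
Put $Q'=Q\cap L_{\mu-2}$. Call a homomorphism $\tau:Q\to G$ \emph{admissible} if it is $P_0$--equivariant and $r_1,r_2,r_3$ commute with $\tau(Q')$. Such a $\tau$ is determined by $\tau(\alpha_1)$, and $\tau_0$ is admissible.

In the next two lemmas we fix an admissible $\tau$ and an index $k$. We write
$$
r=r_k,\qquad d=d_k,\qquad g_l=w_lr,\qquad y_l=[r,\tau(\alpha_l)].
$$
Let $\gamma,\gamma'$ be the edges attached to $\alpha,\beta$ in \S\ref{sss:D4}, and let $v_l\in\Phi(\gamma)$ and $v'_l\in\Phi(\gamma')$ be the involutions in the frame of $w_l$.

\begin{lemma}\label{lem:N}
We have
\begin{equation}\label{eq:y}
y_l=g_l\tau(\alpha_l)g_l^{-1},\qquad ry_lr=y_l^{-1},\qquad w_ly_lw_l=y_l\tau(\alpha_l).
\end{equation}
The group $N$ generated by $\Phi(\beta)$, $g_lv_lg_l^{-1}$ and $g_lv'_lg_l^{-1}$ does not depend on $l$, and it commutes with $y_1,y_2,y_3$.
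\end{lemma}
\begin{proof}
Choose a root $x$ of $\beta$ with $(x,\alpha_l)=1$. Apply Lemma \ref{lem:extend} to $\Z x+\Z\alpha_l$, the group $\langle w_l\rangle$ and the root of $r$ having product $1$ with $\alpha_l$. This gives \eqref{eq:y}.

Conjugation by an element of $\Phi(\beta)$ fixes $r$ and multiplies $\tau(\alpha_l)$ by an element of $\tau(Q')$. So it fixes $y_l$. The other two generators commute with $y_l$ by \eqref{eq:y}. It remains to prove that $N$ does not depend on $l$.

Conjugating Lemma \ref{lem:braid} by $c_\beta$, we see that $r$ braids with all nine involutions $w_l,v_l,v'_l$. For distinct $w,v$ among these in a common frame, put
$$
\langle w,v\rangle=wrvrw=wvrvw=\langle v,w\rangle.
$$
Thus $g_lv_lg_l^{-1}=\langle w_l,v_l\rangle$ and $g_lv'_lg_l^{-1}=\langle w_l,v'_l\rangle$. We claim that
\begin{equation}\label{eq:triple}
\langle w_l,v_l\rangle=(cr)v_l(cr)^{-1}.
\end{equation}

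Write $c=w_lw$ with $w\in\Phi(\alpha)$. Moving $p_m$ around $o_k$ in either direction turns $\alpha$ into an edge with involutions $r\Phi(\alpha)r$. One of these two edges meets $\gamma$ only at $p_m$. By \S\ref{sss:D4}, $rwr$ commutes with some $v\in\Phi(\gamma)$, and so
$$
(cr)v(cr)^{-1}=g_lvg_l^{-1}.
$$
The left side lies in $(crc)\Phi(\beta)(crc)^{-1}$, so it commutes with $r$ by \eqref{eq:braidrel}. Hence $v$ commutes with $g_l^{-1}rg_l=w_l$. Thus $v=v_l$, proving \eqref{eq:triple}.

By \eqref{eq:triple}, a group containing two of the elements $\langle w_l,v_l\rangle$ contains the third. Fix $l$. One of $c_\beta^{\pm1}$ conjugates $\langle w_l,v'_l\rangle$ to $\langle w_{l'},v_{l'}\rangle$ with $l'\neq l$. So the group defined using $l$ contains all three. Conjugating by $c_\beta$, it contains all nine elements $\langle w,v\rangle$.
\end{proof}

\begin{lemma}\label{lem:scalar}
There are admissible homomorphisms $\tau^\pm$ with
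$$
\tau^\pm(x)=d^{\pm1}\tau(x)d^{\mp1}\qquad\text{for }x\in A_2(\alpha).
$$
They satisfy
\begin{equation}\label{eq:y23}
g_1\tau^+(\alpha_1)g_1^{-1}=y_2,\qquad g_1\tau^-(\alpha_1)g_1^{-1}=y_3.
\end{equation}
\end{lemma}
\begin{proof}
The first formula defines $\tau^\pm$ on $A_2(\alpha)$, equivariantly for $\Phi(\alpha)$. The identities $d=g_1^{-1}g_2c$ and $d^{-1}=g_1^{-1}g_3c^{-1}$ give \eqref{eq:y23}. By Lemma \ref{lem:N}, $\tau^\pm(\alpha_1)$ commutes with $g_1^{-1}Ng_1$. This group contains the three involutions other than $w_1$ in the frame of $w_1$.

We extend $\tau^\pm$ by Lemma \ref{lem:extend}, adding the $\delta_j$, $j\neq11$, in decreasing order. In (b) we take $v=\pm(\delta_{j+1}-\delta_{j+2})$, except that $v=\pm\delta_{j+3}$ for $j=9,10$.

For $j=\mu-2$ and $j=\mu-3$, the group $Q_1\cap\delta_j^\perp$ is spanned by roots conjugate to $\alpha_1$ under $P_1$. The statement about the frame then shows that it equals $C(\delta_j)$.

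For $j\leq\mu-4$, the involution $t_j$ commutes with $d$ and with $\tau(\alpha_1)$. So $C(\delta_j)$ contains $\alpha_1$, and hence all $\delta_l$ with $l\geq j+3$, $l\neq11$. This suffices for $j=9,10$. For the other $j$ we also need $v=\delta_{j+1}-\delta_{j+2}\in C(\delta_j)$. If $j\neq7$, this follows by applying the involution of $v$ to $\delta_{j+4}$.

Let $j=7$ and $e'=e[26]$. By Lemma \ref{lem:transitive}, $e'\in We$. Conjugating $\tau_0$ gives lifts $\tau_1(x)\in W$ of the transformations $E(e',x)$. By Proposition \ref{prop:real} they are equivariant for the stabilizer of $e'$ in $W$. In particular $\tau_1(v)$ commutes with $t_7$.

By \eqref{eq:spread}, some $h\in P_1=\langle t_l:l\geq8,\ l\neq11\rangle$ acts as $E(e',\delta_9)$. It differs from $\tau_1(\delta_9)$ by a central element of $W$, so $\tau_1(v)=[t_v,h]\in P_1$. This element sends $\delta_{37}$ to $\delta_{37}+v+e'$. Hence $v\in C(\delta_7)$, and $\tau^\pm$ is defined on all of $Q$.

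For admissibility it is enough that each $r_{k'}$ commute with $\tau^\pm(x)$ for one root $x$ of $\beta$, because $r_{k'}$ commutes with $W_{\mu-2}$.

Suppose that $k'=k$. Choose $x$ with $(x,\alpha_1)=1$. Then $h=w_1t_x$ sends $\alpha_1$ to $x$, so $\tau^\pm(x)$ commutes with $hg_1^{-1}t_xg_1h^{-1}$. The involutions $t_x,w_1,r$ satisfy the Coxeter relations of $\mathfrak S_4$, and computing there shows that this element is $r$.

Suppose that $k'\neq k$. Take a braid $h$ of the last three points that moves $p_m$ past the other two and carries $\beta$ to $\alpha$. Choose the side on which it passes so that the image of the leg to $o_{k'}$ avoids $\alpha$ and the leg to $o_k$. Then $hr_{k'}h^{-1}$ commutes with $d$ and with $\tau(A_2(\alpha))$, hence with $\tau^\pm(A_2(\alpha))$. Conjugating by $h^{-1}\in P_0$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:r0}
Every admissible $\tau$ is equivariant under $r_0$.
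\end{lemma}
\begin{proof}
This is clear on $Q'$. By Lemma \ref{lem:sphere}, $r_0^{-1}w_lr_0$ lies in $W$. It fixes $e$, so it lies in $P_0$ by Proposition \ref{prop:real}. For a root $x$ of $\beta$ with $(x,\alpha_l)=1$ we obtain
$$
r_0^{-1}\tau(\alpha_l)r_0=[r_0^{-1}w_lr_0,\tau(x)]=\tau(\alpha'_l).
$$
Since $Q=Q'+A_2(\alpha)$, the lemma follows.
\end{proof}

\subsection{The lift over $R$}
Let $\cT$ be the set of admissible homomorphisms obtained from $\tau_0$ by repeated use of Lemma \ref{lem:scalar}, for all $k$ and both signs. Let $Y_k$ be the group generated by the elements $[r_k,\tau(\alpha_1)]$ with $\tau\in\cT$. By \eqref{eq:y} and \eqref{eq:y23}, we get the same set of generators if we use $\alpha_2$ or $\alpha_3$ instead. Define
$$
T=\langle Y_1,Y_2,Y_3,\ \tau(Q):\tau\in\cT\rangle,\qquad Z=\langle\tau(e):\tau\in\cT\rangle.
$$
The group $T$ is generated by $P$--conjugates of $\tau_0(\delta_1)$, so it lies in $P$ and maps to $\cU(e)$. The group $Z$ is central in $P$, because $e\in Q'$.

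\begin{proposition}\label{prop:T}
The group $T$ is normal in $P$ and maps isomorphically onto the group $\cU(e)$ of $\Lambda$.
\end{proposition}
\begin{proof}
\emph{Normality.} The generators of $Y_k$ commute with the $t_j$ for $j\leq\mu-2$, $j\neq11$. Together with \eqref{eq:y}, this shows that $T_k=\langle Y_k,\tau(Q):\tau\in\cT\rangle$ is normalized by $P_0$ and by $r_k$.

Let $k'\neq k$, and choose $h=c^{\pm1}$ so that $hr_{k'}h^{-1}$ commutes with $r_k$. A generator of $Y_{k'}$ equals $[r_{k'},\tau(x)]$ for any $x\in\alpha_1+A_2(\beta)$. By \S\ref{sss:D4} we can take $x\in h^{-1}A_2(\beta)$. This shows that $hY_{k'}h^{-1}$ commutes with $r_k$. Since $T_{k'}$ is generated by $hY_{k'}h^{-1}$ and the groups $\tau(Q)$, the group $T$ is normal in $P$. We have also found generators of $T$ whose commutators with $r_k$ lie in $Y_k$.

\emph{Commutators.} For $x,x'\in Q$ and $\tau\in\cT$, equivariance under $\tau_0(x)\in P_0$ gives
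\begin{equation}\label{eq:comm}
[\tau_0(x),\tau(x')]=\tau(e)^{-(x,x')}.
\end{equation}
Conjugating by a word in the $d_k$, we get $[\tau(x),\tau'(x')]\in Z$ for all $\tau,\tau'\in\cT$ and $x,x'\in A_2(\alpha)$. The lattices $\Z\delta_1+\Z\delta_2$ and $\Z\delta_1+\Z\delta_3$ are $P_0$--conjugate to $A_2(\alpha)$, through a chain of root systems $A_3$. Hence the subgroup
$$
\{g\in T:[g,\tau(\delta_1)]\in Z\}
$$
contains $\tau'(\delta_j)$ for $j\leq3$ and all $\tau'\in\cT$. It is normalized by the $t_j$ with $j\geq4$, $j\neq11$, and by the $r_k$. So it is all of $T$. It follows that $T/Z$ is abelian. We write it additively.

\emph{Scalars.} Let $\mathcal R\subset T/Z$ be spanned by the elements $\tau(\alpha_1)$, $\tau\in\cT$. It is the module generated by $\tau_0(\alpha_1)$ under conjugation by the $d_k^{\pm1}$. Since $\alpha_1+\alpha_2+\alpha_3=0$, we have $y_1+y_2+y_3=0$ in $T/Z$. By \eqref{eq:y23} this says
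$$
1+d_k+d_k^{-1}=0\quad\text{on }\mathcal R.
$$
By \eqref{eq:ddd} and Lemma \ref{lem:sphere}, $d_1d_2d_3$ preserves $L$. It commutes with $w_1$, so it sends $\alpha_1$ to $\pm\alpha_1$. Lemma \ref{lem:r0} then gives
$$
d_1d_2d_3=\pm1\quad\text{on }\mathcal R.
$$
These relations show that the ring generated by the $d_k$ is spanned by $1,d_1,d_2,d_1d_2$. So $\mathcal R$ is generated by four elements.

The natural $P$--equivariant map $\pi:T/Z\to e^\perp/eR$ sends $\mathcal R$ onto $\alpha_1R\cong\Z^4$. Hence it identifies $\mathcal R$ with $R$. We write $\pi\tau(\alpha_1)=\alpha_1u_\tau$.

\emph{The quotient $T/Z$.} Let $\tilde\Lambda_e\subset\tilde\Lambda$ be spanned over $R$ by $Q$ and the $\vartheta_k$. A linear relation among the $\tau(\alpha_1)$ in $T/Z$ persists under conjugation by $P$. So there is a well--defined additive surjection
$$
\varphi:\tilde\Lambda_e\to T/Z,\qquad\varphi(xu_\tau)=\tau(x)\ \ (x\in Q),\qquad\varphi(\vartheta_ku_\tau)=[r_k,\tau(\alpha_1)].
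$$
The composite $\pi\varphi$ is the natural surjection. By Lemma \ref{lem:sphere} its kernel is $eR+\nu_1R+\nu_2R$.

The map $\varphi$ commutes with $r_k$. Indeed, both $(r_k-1)\varphi(x)$ and $\varphi((\rho_{\vartheta_k}-1)x)$ lie in $\varphi(\vartheta_kR)$, on which $\pi$ is injective. Lemma \ref{lem:r0} now gives $\varphi(\nu_lR)=0$, and $\varphi(eR)=0$ by the definition of $Z$. Hence $\pi$ is an isomorphism.

\emph{The centre.} By \eqref{eq:comm}, the commutator with $\tau_0(\alpha_2)$ is a surjective homomorphism $R=\mathcal R\to Z$ that kills $\Z$. Its composite with the map to $I\subset\cU(e)$ is $u\mapsto\pm(u-\bar u)$, which is surjective with kernel $\Z$. Hence $Z\cong I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
We apply Proposition \ref{prop:criterion} to $G$ and $\Lambda$. Let $H$ be the centralizer of $\sigma$ in $P$. It contains $H_0$ and the $r_k$, so $P=TH$, and (i) follows from Proposition \ref{prop:T}. Condition (iii) was checked in Proposition \ref{prop:real}.

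For (ii), add the $\vartheta_k$ to the list of roots used in that proof. The enlarged list spans $\{e,f,e'\}^\perp\subset\Lambda$ over $R$. Conjugating $E(e',\alpha_1)$ by the $d_k\in H$ shows that $H$ induces a transformation $E(e',\alpha_1u)$ for each $u\in R$. By \eqref{eq:spread}, and by taking commutators, it induces the whole group $\cU(e')$ of $\{e,f\}^\perp$. As before, conjugation by $t_{37}$ and Lemma \ref{lem:transitive} give (ii).

All the generators of $G$ are conjugate to $\sigma$. Hence the kernel $K$ of $G\to\Gamma$ is central.

The group $\Gamma$ contains $\langle\cU(e),\cU(f)\rangle$. By Lemma \ref{lem:transitive} this subgroup contains $\cU(e_1)$ for every unimodular $e_1$ with $q(e_1)=0$. It is therefore an infinite normal subgroup of $\mathrm{Aut}(\Lambda,q)$, which by Lemma \ref{lem:V} is an arithmetic lattice in $\Sp(p,5p+5)$. By the normal subgroup theorem \cite[Ch.~IV]{Margulis} it has finite index, and so does $\Gamma$.

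Finally, there is an exact sequence $H_2(\Gamma,\Z)\to K\to H_1(G,\Z)$. The last group is finite, since $G$ is generated by finitely many involutions. The first is finitely generated. When the $\Q$--rank is large, Borel's theorem \cite{Borel} identifies $H^2(\Gamma,\mathbb R)$ with the space of invariant $2$--forms on the symmetric space. This space is zero, because $\Sp(p,5p+5)$ is not of hermitian type. Hence $K$ is finite.
\end{proof}

\end{document}
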